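\documentclass{article}
\title{Pairwise near-optimal coupling of all log-concave distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[colorlinks=true,citecolor=black,urlcolor=blue,linkcolor=blue]{hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}

\begin{document}

\maketitle

\begin{abstract}
We show that all log-concave distributions on $\R^n$ can be realized on a single probability space so that the mean square distance between any two of them is at most $50$ times the least value possible for that pair. The constant does not depend on the dimension. Consequently, the log-concave measures with the Wasserstein metric embed in Hilbert space with universally bounded distortion, and the Wasserstein distance between two convex bodies can be approximated within a constant factor in polynomial time. The coupling is stochastic localization, driven by a common Brownian motion. The bound is sharp up to the constant. No such bound holds for arbitrary distributions, or for the distance in place of its square.
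\end{abstract}

\section{Introduction}

A \textbf{coupling} of a family of probability measures on $\R^n$ is a family of random vectors $(X_\mu)$, all defined on one probability space, such that $X_\mu$ has law $\mu$. The \textbf{Wasserstein distance} between two measures with finite second moments is given by
\[
  W_2(\mu,\nu)^2=\min \E|X_\mu-X_\nu|^2,
\]
where $|\cdot|$ is the Euclidean norm and the minimum runs over couplings of the pair. We are concerned with couplings of many measures which come close to this minimum for every pair at once.

When the cost $|x-y|^2$ is replaced by $\mathbf 1_{x\ne y}$, the minimum is the total variation distance, and it is known that one coupling can serve all pairs within a factor of $2$; see Kleinberg and Tardos~\cite{KT} and Angel and Spinka~\cite{AS}. Angel and Spinka asked which bounds of this kind are available for other cost functions on $\R^n$. The case of most interest in optimal transport is the quadratic cost. On the line, the quantile coupling is optimal for all pairs. In the plane, however, no constant factor is possible, as was shown by Li and Anantharam~\cite{LA}.

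Here is an example. Let $m\ge3$, let $v_j=(\cos\frac{\pi j}m,\sin\frac{\pi j}m)$, and let $\mu_j$ be uniform on $\{v_j,-v_j\}$, so that $\mu_m=\mu_0$. Then $W_2(\mu_j,\mu_{j+1})^2\le\pi^2/m^2$. In any coupling, write $X_{\mu_j}=\sigma_jv_j$. Since $\sigma_m=-\sigma_0$, the sign must change somewhere, and so
\[
  \sum_{j=0}^{m-1}\E|X_{\mu_j}-X_{\mu_{j+1}}|^2\ge2 .
\]
Some pair therefore loses a factor of at least $2m/\pi^2$.

Our main result is that convexity removes every obstruction of this sort, in every dimension. A probability measure on $\R^n$ is \textbf{log-concave} if it has a density $e^{-V}$, with $V$ convex and possibly infinite, on some affine subspace. Examples are Gaussian measures and uniform measures on convex bodies.

\begin{thm}\label{T:main}
  For every $n$, there is a coupling of all the log-concave probability measures on $\R^n$ such that any two of them satisfy
  \[
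    \E|X_\mu-X_\nu|^2\le 50\,W_2(\mu,\nu)^2 .
  \]
\end{thm}

No smoothness, strict convexity or normalization is assumed. The coupling is explicit: $X_\mu$ is the endpoint of the stochastic localization process of $\mu$, and the same Brownian motion is used for every $\mu$. We describe it in Section~\ref{sec:coupling}, where we also obtain a formula for $W_2$, valid up to a universal factor, which involves no optimization (Proposition~\ref{P:main}).

We mention two consequences. The first is immediate, by viewing $X_\mu$ as an element of $L^2$.

\begin{corollary}\label{C:embed}
  The log-concave probability measures on $\R^n$, with the metric $W_2$, admit a bi-Lipschitz embedding into Hilbert space with distortion at most $\sqrt{50}$.
\end{corollary}

In contrast, Andoni, Naor and Neiman~\cite{ANN} showed that the space of all measures on $\R^3$ does not embed in Hilbert space even coarsely. The second consequence comes from the fact that the coupling can be simulated efficiently. We identify a convex body with its uniform probability measure, and work in the real-number model.

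\begin{corollary}\label{C:alg}
  Let $K,L\subset\R^n$ be convex bodies given by membership oracles, each lying in the ball of radius $r$ about the origin and containing a given ball of radius $1/r$. For any $\eta>0$, a randomized algorithm running in time polynomial in $n$, $r$ and $1/\eta$ finds a number $\widehat W$ such that, with probability at least $0.99$,
  \[
    W_2(K,L)-\eta\le\widehat W\le\sqrt{50}\,W_2(K,L)+\eta .
  \]
\end{corollary}

Theorem~\ref{T:main} is stable under departures from log-concavity. In Section~\ref{sec:beyond} we show that the same coupling has a dimension-free bound on a larger class, which includes Gaussian mixtures with bounded centers. We also show that arbitrary measures can be added to the coupling so that the loss is bounded for every pair with at least one log-concave member.

\medskip

To our knowledge, linear bounds for the quadratic cost were previously known only for families with special structure. Apart from the line, the main example is the Gaussian family: coupling $N(a,\Sigma)$ as $a+\Sigma^{1/2}Z$ loses a factor of at most $2$, by an inequality of Araki and Yamagami~\cite{AY}. For the cost $|x-y|^q$ with $0<q<1$, Li and Anantharam~\cite{LA} coupled all measures with a loss of order $n^{q/2}$, and showed this dependence on the dimension to be necessary.

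The process we use is not new. Stochastic localization is due to Eldan~\cite{Eldan}; we use the version of Lee and Vempala~\cite{LeeV}, which is a time change of the F\"ollmer process. Its dependence on the Brownian path, for a fixed measure, was studied by Mikulincer and Shenfeld~\cite{MS}. Driving two such processes by the same noise is a known way to bound $W_2$ from above; see Lehec~\cite{Lehec} and Eldan, Mikulincer and Zhai~\cite{EMZ}. What we prove is the converse: for log-concave measures, that upper bound is always of the right order.

\medskip

To discuss optimality, we follow \cite{AS} and call a function $f$ a \textbf{coupling bound} for a class of measures if each finite subfamily of the class has a coupling with $\E|X_\mu-X_\nu|^2\le f(W_2(\mu,\nu)^2)$ for all pairs. Theorem~\ref{T:main} says that $50x$ is a coupling bound for log-concave measures. The next result, proved in Section~\ref{sec:optimality}, shows that this is correct at every point up to the constant, and that the choice of cost matters. Let $W_1(\mu,\nu)$ denote the minimum of $\E|X_\mu-X_\nu|$.

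\begin{thm}\label{T:optimal}
  Let $n\ge2$.
  \begin{enumerate}
    \item[(a)] Every coupling bound for the log-concave measures on $\R^n$ satisfies $f(x)\ge2x$ for all $x>0$.
    \item[(b)] There is no constant $C$ such that every finite family of log-concave measures on $\R^n$ has a coupling with $\E|X_\mu-X_\nu|\le C\,W_1(\mu,\nu)$ for all pairs.
  \end{enumerate}
\end{thm}

We have not determined the best constant in Theorem~\ref{T:main}.

\paragraph{Relation to stability of transport maps.}
A natural way to couple many measures is to fix a reference measure and choose a map transporting it to each $\mu$. The quality of the coupling is then the modulus of continuity of the map as a function of $\mu$. For optimal transport maps, this dependence is in general no better than $\frac12$-H\"older~\cite{Gigli}, and the known general estimates are H\"older bounds with dimension-dependent constants~\cite{Berman,DM}. The closest work to ours concerns the heat flow map of Kim and Milman~\cite{KM}, which is the deterministic counterpart of our process. Provided that one of the two targets is sufficiently regular, that map is stable in relative Fisher information~\cite{CPZ}, and is Lipschitz in $W_2$ up to a logarithmic factor~\cite{CEP}. Theorem~\ref{T:main} gives a Lipschitz bound for a transport map from Wiener space. A logarithm would also appear in our setting if each scale of the noise were charged $W_2(\mu,\nu)^2$. The main step of the proof, Lemma~\ref{L:noise}, is to charge each scale only an increment of a monotone function, so that the charges telescope.

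\section{The coupling}\label{sec:coupling}

In this section we construct the coupling and prove Theorem~\ref{T:main}. We write $\hs{\cdot}$ for the Hilbert--Schmidt norm and $\preceq$ for the usual order on symmetric matrices.

\subsection{Construction}

Let $\mu$ be a probability measure on $\R^n$ with an exponential moment, meaning that $\int e^{c|x|}d\mu<\infty$ for some $c>0$. For $t>0$, let $p_t=e^{-V_t}$ be the density of $\mu*N(0,I/t)$. For $\theta\in\R^n$, let $m(t,\theta)$ and $A(t,\theta)$ be the mean and covariance matrix of the probability measure proportional to
\begin{equation}\label{eq:tilt}
  e^{\ip\theta x-t|x|^2/2}\,d\mu(x).
\end{equation}
Differentiating under the integral sign gives $\nabla_\theta m=A$ and
\begin{equation}\label{eq:V}
  \nabla V_t(y)=ty-t\,m(t,ty),\qquad \nabla^2V_t(y)=tI-t^2A(t,ty).
\end{equation}
Throughout this section we assume that, for some constant $b\ge1$,
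\begin{equation}\label{eq:b}
  0\preceq A(t,\theta)\preceq \frac bt\,I\qquad\text{for all $t>0$ and $\theta\in\R^n$}.
\end{equation}
A log-concave measure has an exponential moment, and its functions $V_t$ are convex by Pr\'ekopa's theorem~\cite{Prekopa}. By \eqref{eq:V}, it satisfies \eqref{eq:b} with $b=1$. Other values of $b$ are needed only in Section~\ref{sec:beyond}.

Let $B$ be a standard Brownian motion in $\R^n$, and consider the equation
\begin{equation}\label{eq:SDE}
  d\theta_t=m(t,\theta_t)\,dt+dB_t,\qquad\theta_0=0.
\end{equation}
The drift is smooth near $(0,0)$, thanks to the exponential moment. By \eqref{eq:b}, it is uniformly Lipschitz in $\theta$ once $t$ is bounded away from $0$. Hence there is a unique strong solution. Set
\[
  Y_t=\theta_t/t,\qquad a_t=m(t,\theta_t),\qquad A_t=A(t,\theta_t),\qquad S_t=\nabla V_t(Y_t)=\theta_t-ta_t .
\]

We use the following standard description of the solution; see \cite{EM,KP}. The process $(\theta_t)$ has the law of $(tX+\beta_t)$, where $X$ has law $\mu$ and $\beta$ is an independent Brownian motion, and \eqref{eq:tilt} with $\theta=\theta_t$ is the conditional law of $X$ given the process up to time $t$. In particular, the limit
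\[
  X_\mu:=\lim_{t\to\infty}Y_t
\]
exists almost surely and in $L^2$, and has law $\mu$. Using the same $B$ for every $\mu$ defines our coupling. We record three further consequences of this description.
\begin{enumerate}
  \item[(i)] $Y_t$ has density $p_t$. For $u<t$, the increment $Y_u-Y_t$ has law $N(0,(\frac1u-\frac1t)I)$ and is independent of $Y_t$.
  \item[(ii)] $a_t$ is the conditional expectation of $X_\mu$ given $B$ up to time $t$. It is thus a martingale, and It\^o's formula gives $da_t=A_t\,dB_t$. Hence $X_\mu=a_0+\int_0^\infty A_t\,dB_t$, where $a_0$ is the mean of $\mu$.
  \item[(iii)] By \eqref{eq:SDE} and (ii),
  \begin{equation}\label{eq:S}
    S_t=\int_0^t(I-uA_u)\,dB_u\qquad\text{and}\qquad dY_t=\frac{dB_t}t-\frac{\nabla V_t(Y_t)}{t^2}\,dt .
  \end{equation}
\end{enumerate}

Now fix a second measure $\nu$ satisfying the same assumptions. A prime always marks the object associated with $\nu$, and never a derivative. Put
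\[
  W=W_2(\mu,\nu),\qquad \delta=|a'_0-a_0|^2,\qquad \cE=\int_0^\infty\E\hs{A'_t-A_t}^2\,dt .
\]
By (ii), $\E|X_\mu-X_\nu|^2=\delta+\cE$, and in particular $\cE<\infty$. Theorem~\ref{T:main} follows from the next proposition.

\begin{prop}\label{P:main}
  If $\mu$ and $\nu$ are log-concave, then
  \[
    W^2-\delta\le\cE\le50\,(W^2-\delta).
  \]
\end{prop}

The first inequality holds because $(X_\mu,X_\nu)$ is a coupling. To prove the second, we compare $(Y_t,Y'_t)$ at each time $t$ with an optimal coupling of $p_t$ and $p'_t$. Convexity bounds the growth of $\E|Y'_t-Y_t|^2$ by the correlation between the optimal displacement and a certain martingale. We then show that a large correlation would allow us to construct a coupling, at an earlier time, that is better than optimal.

\subsection{Comparison with optimal couplings}

Define
\[
  Z_t=Y'_t-Y_t,\qquad G_t=S_t-S'_t,\qquad M_t=t(A'_t-A_t),\qquad z(t)=\E|Z_t|^2 .
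\]
By \eqref{eq:b}, the symmetric matrix $M_t$ has operator norm at most $b$. By \eqref{eq:S} and the identity $Y_t=a_t+S_t/t$,
\[
  G_t=\int_0^tM_u\,dB_u,\qquad Z_t=a'_0-a_0+\int_0^t\Big(\frac1u-\frac1t\Big)M_u\,dB_u .
\]
The It\^o isometry now gives $z(t)=\delta+\int_0^t(\frac1u-\frac1t)^2\,\E\hs{M_u}^2\,du$, and
\begin{equation}\label{eq:z}
  \frac{dz}{dt}=\frac2{t^2}\,\E\ip{G_t}{Z_t},\qquad z(0+)=\delta,\qquad z(\infty)=\delta+\cE .
\end{equation}

Let $w(t)=W_2(p_t,p'_t)^2$. Adding the same independent Gaussian to both members of a coupling leaves its cost unchanged, and the cost is always at least the squared distance between the means. Therefore
\begin{equation}\label{eq:w}
  w\text{ is non-decreasing},\qquad \delta\le w(t)\le W^2 .
\end{equation}
By Brenier's theorem~\cite{Brenier}, the optimal coupling of $p_t$ and $p'_t$ is unique, and each coordinate is a function of the other. Let $T_t$ be the optimal map from $p'_t$ to $p_t$, and let $T'_t$ be the optimal map from $p_t$ to $p'_t$. Then $(T_t(Y'_t),Y'_t)$ and $(Y_t,T'_t(Y_t))$ are two copies of the optimal coupling. Their displacements
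\[
  R_t=Y'_t-T_t(Y'_t),\qquad R'_t=T'_t(Y_t)-Y_t
\]
satisfy $\E|R_t|^2=\E|R'_t|^2=w(t)$. We will need no regularity of these maps.

The first lemma is the infinitesimal form of \eqref{eq:w}. It is well known, being also a consequence of the displacement convexity of entropy~\cite{McCann}, and we include a short proof.

\begin{lemma}\label{L:monotone}
  For every $t>0$, we have $\E\ip{S'_t}{R_t}\le\E\ip{S_t}{R'_t}$.
\end{lemma}

\begin{proof}
  Let $(U_t,U'_t)$ be an optimal coupling of $p_t$ and $p'_t$. Starting from this pair at time $t$, solve the second equation in \eqref{eq:S}, for $\mu$ and for $\nu$, with a common Brownian motion independent of the pair. By uniqueness, the solutions $(U_r)_{r\ge t}$ and $(U'_r)_{r\ge t}$ have the laws of $(Y_r)_{r\ge t}$ and $(Y'_r)_{r\ge t}$. Hence, for $s>t$,
  \[
    0\le w(s)-w(t)\le\E|U'_s-U_s|^2-\E|U'_t-U_t|^2
    =\int_t^s\frac2{r^2}\,\E\ip{\nabla V_r(U_r)-\nabla V'_r(U'_r)}{U'_r-U_r}\,dr .
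  \]
  The integrand is continuous, since $Y,Y',S,S'$ are continuous in $L^2$. It is therefore non-negative at $r=t$, where it equals $2t^{-2}(\E\ip{S_t}{R'_t}-\E\ip{S'_t}{R_t})$.
\end{proof}

Apart from \eqref{eq:b}, the next lemma is the only place where log-concavity is used.

\begin{lemma}\label{L:convex}
  If $\mu$ and $\nu$ are log-concave, then for every $t>0$,
  \[
    \E\ip{G_t}{Z_t}\le\E\ip{G_t}{R_t+R'_t}.
  \]
\end{lemma}

\begin{proof}
  We have $T_t(Y'_t)-Y_t=Z_t-R_t$ and $T'_t(Y_t)-Y'_t=R'_t-Z_t$. By convexity of $V_t$ and $V'_t$,
  \begin{equation}\label{eq:tangent}
  \begin{aligned}
    \ip{S_t}{Z_t-R_t}&\le V_t(T_t(Y'_t))-V_t(Y_t),\\
    \ip{S'_t}{R'_t-Z_t}&\le V'_t(T'_t(Y_t))-V'_t(Y'_t).
  \end{aligned}
  \end{equation}
  The functions $V_t$ and $V'_t$ grow at most quadratically, so all terms are integrable. Each right-hand side is a difference of two variables with the same law, and has mean zero. Adding the expectations gives
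  \begin{align*}
    \E\ip{G_t}{Z_t}&\le\E\ip{S_t}{R_t}-\E\ip{S'_t}{R'_t}\\
    &=\E\ip{G_t}{R_t+R'_t}+\E\ip{S'_t}{R_t}-\E\ip{S_t}{R'_t}.
  \end{align*}
  Now apply Lemma~\ref{L:monotone}.
\end{proof}

\subsection{Adding correlated noise}

We come to the main step. Going backward in time amounts to adding Gaussian noise to both measures, and if the same noise is added to both, the cost of a coupling stays the same. We make the two noises differ slightly, so that their difference cancels part of the displacement. To do so, we complete a stochastic integral to a Gaussian vector by means of an independent Brownian motion. That device goes back to Maurey, and is used for example in~\cite{EL}.

\begin{lemma}\label{L:noise}
  Let $0<u<v\le t$ and $\lambda>0$, and define $u_*$ by
  \[
    \frac1{u_*}=\frac1u+\lambda^2b^2(v-u).
  \]
  Then, for both $Q=R_t$ and $Q=R'_t$,
  \[
    \E\Big\langle Q,\int_u^vM_r\,dB_r\Big\rangle\le\frac{w(t)-w(u_*)}{2\lambda}+\lambda\int_u^v\E\hs{M_r}^2\,dr .
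  \]
\end{lemma}

\begin{proof}
  Let $\widetilde B$ be a Brownian motion independent of $B$, and let $N_r=(b^2I-M_r^2)^{1/2}$. For $Q=R_t$, define
  \begin{align*}
    U&=T_t(Y'_t)+(Y'_u-Y'_t)+\lambda b\,(\widetilde B_v-\widetilde B_u),\\
    U'&=Y'_u+\lambda\int_u^v\big({-M_r}\,dB_r+N_r\,d\widetilde B_r\big).
  \end{align*}
  By (i), the three summands of $U$ are independent. The first has density $p_t$, and the other two are centered Gaussians with total covariance $(\frac1{u_*}-\frac1t)I$. So $U$ has density $p_{u_*}$. Since $M_r^2+N_r^2=b^2I$, L\'evy's characterization of Brownian motion shows that the integral in $U'$ has law $N(0,b^2(v-u)I)$ and is independent of $Y'_u$. So $U'$ has density $p'_{u_*}$.

  The difference between the two vectors is
  \[
    U'-U=Q-\lambda\int_u^vM_r\,dB_r+\lambda\int_u^v(N_r-bI)\,d\widetilde B_r .
  \]
  The first two terms are functions of $B$, and the third has conditional mean zero given $B$. Moreover, $\hs{N_r-bI}\le\hs{M_r}$, because $0\le b-\sqrt{b^2-x^2}\le|x|$ for $|x|\le b$. Thus
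  \[
    w(u_*)\le\E|U'-U|^2\le w(t)-2\lambda\,\E\Big\langle Q,\int_u^vM_r\,dB_r\Big\rangle+2\lambda^2\int_u^v\E\hs{M_r}^2\,dr ,
  \]
  which is the claim.

  For $Q=R'_t$, take instead
  \[
    U=Y_u+\lambda\int_u^v\big(M_r\,dB_r+N_r\,d\widetilde B_r\big),\qquad
    U'=T'_t(Y_t)+(Y_u-Y_t)+\lambda b\,(\widetilde B_v-\widetilde B_u).
  \]
  These have the same laws as before, and the formula for $U'-U$ changes only in the sign of its last term.
\end{proof}

It remains to sum over scales.

\begin{lemma}\label{L:sum}
  Let $0<\alpha\le\frac1{5b}$. There is a measurable function $q\ge0$ such that $\E\ip{G_t}{R_t+R'_t}\le t^2q(t)$ for all $t>0$, and
  \[
    \int_0^\infty q(t)\,dt\le\frac5{2\alpha}(W^2-\delta)+\frac{5\alpha}4\,\cE .
  \]
\end{lemma}

\begin{proof}
  For $k\ge0$, apply Lemma~\ref{L:noise} with $u=t/4^{k+1}$, $v=t/4^k$ and $\lambda=\alpha4^k/t$. Then $u_*=t/(4^k\ell)$, where
  \[
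    \ell=4+\tfrac34\alpha^2b^2\le4.03 .
  \]
  The corresponding stochastic integrals sum to $G_t$ in $L^2$. Adding the bounds for $R_t$ and $R'_t$, we may therefore take $q=q_1+q_2$, where
  \[
    q_1(t)=\sum_{k\ge0}\frac{w(t)-w(t/(4^k\ell))}{\alpha4^k\,t},\qquad
    q_2(t)=\sum_{k\ge0}\frac{2\alpha4^k}{t^3}\int_{t/4^{k+1}}^{t/4^k}\E\hs{M_r}^2\,dr .
  \]

  The integral of $q_1$ telescopes. Indeed, for $L>1$ and $0<t_0<t_1$, \eqref{eq:w} gives
  \[
    \int_{t_0}^{t_1}\big(w(t)-w(t/L)\big)\frac{dt}t
    =\int_{t_1/L}^{t_1}w(t)\frac{dt}t-\int_{t_0/L}^{t_0}w(t)\frac{dt}t\le(W^2-\delta)\log L .
  \]
  Hence
  \[
    \int_0^\infty q_1(t)\,dt\le\frac{W^2-\delta}\alpha\sum_{k\ge0}\frac{k\log4+\log\ell}{4^k}
    =\frac{W^2-\delta}\alpha\Big(\frac49\log4+\frac43\log\ell\Big),
  \]
  and the last bracket is less than $2.48$.

  For $q_2$, we exchange the order of integration. Since $\int_{4^kr}^{4^{k+1}r}t^{-3}\,dt=\frac{15}{32}16^{-k}r^{-2}$ and $\int_0^\infty r^{-2}\,\E\hs{M_r}^2\,dr=\cE$, we get
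  \[
    \int_0^\infty q_2(t)\,dt=\frac{15\alpha}{16}\sum_{k\ge0}4^{-k}\,\cE=\frac{5\alpha}4\,\cE.\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main}]
  Take $b=1$ and $\alpha=\frac15$. By \eqref{eq:z} and Lemmas~\ref{L:convex} and~\ref{L:sum},
  \[
    \frac\cE2=\int_0^\infty\E\ip{G_t}{Z_t}\frac{dt}{t^2}\le\frac{25}2(W^2-\delta)+\frac\cE4 .
  \]
  As $\cE$ is finite, it follows that $\cE\le50(W^2-\delta)$.
\end{proof}

\section{Extensions and simulation of the coupling}

\subsection{Beyond log-concavity}\label{sec:beyond}

The proof tolerates a failure of convexity, provided that it is summable over scales. Say that $\mu$ has \textbf{defect} at most $\kappa$ if it has an exponential moment and there is a measurable function $\eps\colon(0,\infty)\to[0,\kappa]$ such that
\[
  \nabla^2V_t\succeq-t\,\eps(t)I\quad\text{for all }t>0,\qquad\text{and}\qquad\int_0^\infty\eps(t)\frac{dt}t\le\kappa .
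\]
By \eqref{eq:V}, such a measure satisfies \eqref{eq:b} with $b=1+\kappa$, so $X_\mu$ is defined. Log-concave measures have defect $0$.

For another example, let $\mu=\rho*N(0,\sigma^2I)$, where $\rho$ is any probability measure supported in a ball of radius $r$. Then $p_t$ is the density of $\rho*N(0,sI)$ with $s=\sigma^2+1/t$. Formula \eqref{eq:V}, applied to $\rho$, gives $\nabla^2V_t\succeq-(r^2/s^2)I$. So we may take $\eps(t)=r^2t/(1+\sigma^2t)^2$, and the defect is at most $r^2/\sigma^2$.

\begin{prop}\label{P:defect}
  If $\mu$ and $\nu$ have defect at most $\kappa$, then
  \[
    \E|X_\mu-X_\nu|^2\le50e^{9\kappa}\,W_2(\mu,\nu)^2 .
  \]
\end{prop}

\begin{proof}
  Let $\eps$ and $\eps'$ be the functions for $\mu$ and $\nu$. The inequalities \eqref{eq:tangent} remain true if we add $\frac12t\eps(t)|Z_t-R_t|^2$ and $\frac12t\eps'(t)|R'_t-Z_t|^2$ to their right-hand sides. Each of the two squares has mean at most $2(z(t)+W^2)$. Lemmas~\ref{L:monotone}, \ref{L:noise} and~\ref{L:sum} apply as they stand, and the proof of Lemma~\ref{L:convex} together with \eqref{eq:z} gives
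  \[
    \frac{dz}{dt}\le2q(t)+\frac{2(\eps(t)+\eps'(t))}t\,\big(z(t)+W^2\big).
  \]
  Here we take $\alpha=e^{-4\kappa}/5$, which is at most $1/(5b)$. By Gronwall's inequality,
  \[
    \delta+\cE+W^2\le e^{4\kappa}\Big(\delta+W^2+2\int_0^\infty q(t)\,dt\Big)
    \le e^{4\kappa}(\delta+W^2)+25e^{8\kappa}(W^2-\delta)+\frac\cE2 .
  \]
  Rearranging, and discarding a negative multiple of $\delta$, we find that
  \[
    \delta+\cE\le\big(50e^{8\kappa}+2(e^{4\kappa}-1)\big)W^2\le50e^{9\kappa}W^2.\qedhere
  \]
\end{proof}

For completely general measures, we modify the coupling. Let $\Delta(\mu)$ be the $W_2$-distance from $\mu$ to the set of log-concave measures.

\begin{prop}\label{P:general}
  Any countable family of probability measures on $\R^n$ with finite second moments has a coupling $(\widetilde X_\mu)$ such that, for all pairs,
  \[
    \big(\E|\widetilde X_\mu-\widetilde X_\nu|^2\big)^{1/2}\le\sqrt{50}\,W_2(\mu,\nu)+(1+\sqrt{50})\big(\Delta(\mu)+\Delta(\nu)\big).
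  \]
  In particular, $\E|\widetilde X_\mu-\widetilde X_\nu|^2\le230\,W_2(\mu,\nu)^2$ whenever at least one of $\mu$ and $\nu$ is log-concave.
\end{prop}

\begin{proof}
  Weak limits of log-concave measures are log-concave~\cite{Borell}, balls in $W_2$ are tight, and $W_2$ is weakly lower semicontinuous. So each $\mu$ has a nearest log-concave measure $\bar\mu$. Given $X_{\bar\mu}$, use additional randomness to generate $\widetilde X_\mu$ so that $(X_{\bar\mu},\widetilde X_\mu)$ is an optimal coupling of $\bar\mu$ and $\mu$. The bound follows from Theorem~\ref{T:main} and the triangle inequalities in $L^2$ and in $W_2$. If $\mu$ is log-concave, then $\Delta(\mu)=0$ and $\Delta(\nu)\le W_2(\mu,\nu)$, and $(1+2\sqrt{50})^2<230$.
\end{proof}

\subsection{Approximating the Wasserstein distance}

We use the following result of Lov\'asz and Vempala~\cite{LV}, in the special case that we need. If $\mu$ is uniform on a convex body as in Corollary~\ref{C:alg}, then the measure \eqref{eq:tilt} can be sampled within total variation distance $\zeta$ in time polynomial in $n$, $r$, $t$, $|\theta|$ and $1/\zeta$. By averaging samples, $m(t,\theta)$ can be estimated with $L^2$ error $\gamma$ in time polynomial in $n,r,t,|\theta|$ and $1/\gamma$.

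\begin{proof}[Proof of Corollary~\ref{C:alg}]
  Let $\mu$ be uniform on $K$, and write $\|\cdot\|_2$ for the $L^2$ norm of a random vector. We solve \eqref{eq:SDE} by Euler's method with step $h$ up to time $\tau=Nh$. That is, $\hat\theta_0=0$ and
  \[
    \hat\theta_{k+1}=\hat\theta_k+h\,\hat m_k+B_{(k+1)h}-B_{kh},
  \]
  where $\hat m_k$ is an estimate of $m(kh,\hat\theta_k)$ with error $\gamma$. Let $e_k=\|\hat\theta_k-\theta_{kh}\|_2$.

  Since $\hs{A_t}\le\operatorname{tr}A_t\le r^2$, property (ii) gives $\|a_s-a_{kh}\|_2\le r^2\sqrt h$ for $kh\le s\le(k+1)h$. For $k\ge1$, the function $m(kh,\cdot)$ is $\frac1{kh}$-Lipschitz. With $\xi=\gamma+r^2\sqrt h$, it follows that
  \[
    e_1\le h\xi,\qquad e_{k+1}\le\Big(1+\frac1k\Big)e_k+h\xi\quad(k\ge1).
  \]
  Dividing by $k+1$ and summing yields $e_N/\tau\le\xi(1+\log N)$. Also, $\|Y_\tau-X_\mu\|_2=\sqrt{n/\tau}$. Let $\widehat X_\mu$ be the projection of $\hat\theta_N/\tau$ onto the ball of radius $r$. Then
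  \[
    \|\widehat X_\mu-X_\mu\|_2\le\sqrt{n/\tau}+(\gamma+r^2\sqrt h)(1+\log N),
  \]
  which is at most $\eta/4$ for suitable polynomially bounded $\tau$, $1/h$ and $1/\gamma$.

  Do the same for the uniform measure $\nu$ on $L$, with the same Brownian increments. By Theorem~\ref{T:main}, $\|\widehat X_\mu-\widehat X_\nu\|_2$ lies between $W-\eta/2$ and $\sqrt{50}\,W+\eta/2$. The variable $|\widehat X_\mu-\widehat X_\nu|^2$ is bounded by $4r^2$, so polynomially many independent repetitions estimate its mean within $\eta^2/4$ with probability $0.995$. We output the square root of the estimate. Finally, with probability $0.995$ all the vectors $\hat\theta_k$ that arise are polynomially bounded, and we abort if they are not.
\end{proof}

\section{Optimality of coupling bounds}\label{sec:optimality}

In this section we prove Theorem~\ref{T:optimal}. It suffices to consider $n=2$, since measures on the plane may be regarded as measures on $\R^n$.

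\subsection{The constant}

We replace the random signs in the example from the introduction by Gaussian variables. A sign has to jump, whereas a Gaussian variable can turn gradually into its negative, at the price of doubling the cost. The same phenomenon underlies the Euclidean distortion $\sqrt2$ of the quotient $\R^2/\{\pm1\}$; see~\cite{CIM}.

\begin{proof}[Proof of Theorem~\ref{T:optimal}(a)]
  Fix $x>0$ and $m\ge3$, and let $c=\cos(\pi/m)$. Choose $r$ so that $2r^2(1-c)=x$. With $v_j$ as in the introduction, let $\mu_j$ be the law of $rgv_j$, where $g$ is a standard Gaussian variable. Again $\mu_m=\mu_0$.

  In any coupling we have $X_{\mu_j}=rg_jv_j$, where each $g_j$ is a standard Gaussian and $g_m=-g_0$. Moreover,
  \[
    \E|X_{\mu_j}-X_{\mu_{j+1}}|^2=2r^2\big(1-c\,\E[g_jg_{j+1}]\big).
  \]
  For a single pair this is minimized by $g_j=g_{j+1}$, so $W_2(\mu_j,\mu_{j+1})^2=x$. The $g_j$ are unit vectors in $L^2$, and the angle between $g_0$ and $g_m$ is $\pi$. Hence the angle between some consecutive two is at least $\pi/m$, that is, $\E[g_jg_{j+1}]\le c$. For that pair, the cost is at least $2r^2(1-c^2)=(1+c)x$. Thus $f(x)\ge(1+\cos\frac\pi m)x$, and we let $m\to\infty$.
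\end{proof}

\subsection{The cost function}

The distance $W_1$ depends only on the difference of the two measures. As a result, log-concavity is of no help for this cost.

\begin{proof}[Proof of Theorem~\ref{T:optimal}(b)]
  Naor and Schechtman~\cite{NS} proved that the probability measures on the grid $\{0,\dots,k\}^2$, with the metric $W_1$, require distortion at least a constant times $\sqrt{\log k}$ to embed in $L^1$. Embeddability in $L^1$ with a given distortion is determined by finite subsets. So for every $D$ there are finitely many measures $\nu_1,\dots,\nu_m$ on the plane whose $W_1$-metric does not embed in $L^1$ with distortion $D$. After a small perturbation, we may assume that they have smooth, compactly supported densities.

  Let $\gamma$ be the standard Gaussian measure and put $\mu_i=(1-s)\gamma+s\nu_i$. As $s\to0$, the Hessian of the negative logarithm of the density of $\mu_i$ converges uniformly to $I$. Hence all the $\mu_i$ are log-concave for small $s>0$. By Kantorovich duality, $W_1(\mu_i,\mu_j)=s\,W_1(\nu_i,\nu_j)$. A coupling of the $\mu_i$ with constant $C$ would embed this metric with distortion $C$ in the space of integrable $\R^2$-valued random variables, and therefore with distortion $\sqrt2\,C$ in $L^1$. This is impossible for $D=\sqrt2\,C$.
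\end{proof}

\section{Open Questions}

Theorems~\ref{T:main} and~\ref{T:optimal} leave a gap between $2$ and $50$, and we have made little effort to optimize the upper bound.

\begin{question}
  What is the smallest constant for which Theorem~\ref{T:main} holds in all dimensions?
\end{question}

Among the costs $|x-y|^p$ with $p\ge1$, we have settled the cases $p=1$ and $p=2$. The proof of Lemma~\ref{L:convex} depends on the inner product, and we do not see how to adapt it to other exponents.

\begin{question}
  Let $1<p<\infty$. Is there a constant $C_p$ such that $\E|X_\mu-X_\nu|^p\le C_p\,W_p(\mu,\nu)^p$ for all log-concave $\mu$ and $\nu$?
\end{question}

In Proposition~\ref{P:general}, a general measure is handled by first projecting it onto the log-concave ones. It would be preferable to run its own localization process. The difficulty is that the matrices $M_t$ are then unbounded.

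\begin{question}
  Does the coupling of Section~\ref{sec:coupling} satisfy $\E|X_\mu-X_\nu|^2\le C\,W_2(\mu,\nu)^2$ when $\mu$ is log-concave and $\nu$ is an arbitrary compactly supported measure?
\end{question}

Lastly, Lemmas~\ref{L:monotone} and~\ref{L:convex} apply to any coupling of $p_t$ and $p'_t$, but Lemma~\ref{L:noise} makes essential use of the Brownian noise.

\begin{question}
  Does Theorem~\ref{T:main} hold, with some universal constant, for the coupling given by the Kim--Milman maps?
\end{question}

\end{document}
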